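\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{exam}[prop]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Hom}{\operatorname{Hom}}
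\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ra}{\rightarrow}

\title{The existence of a real point is a derived invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Derived equivalent varieties have the same dimension, canonical ring,
and Hochschild homology. However, they need not be birational, and an
equivalence may carry the structure sheaf of a point to a vector bundle
or to a complex with many cohomology sheaves. Esnault asked whether the
existence of a rational point is nevertheless preserved
\cite[Question~2]{AB}. The answer depends on the setting:
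\begin{itemize}
\item it is positive for curves of genus one over any field \cite{AKW};
\item it is positive over finite fields in dimension at most three
\cite{Hon1,Hon2};
\item it is positive for K3 surfaces over $\bR$, by work of Hassett and
Tschinkel \cite{HT};
\item it is negative for K3 surfaces over $\bR$ if twisting by Brauer
classes is allowed \cite{ADPZ};
\item it is negative over $\bQ$, and over $\bF_q(t)$ for odd $q$, by
work of Addington, Antieau, Frei, and Honigs \cite{AAFH}.
\end{itemize}
The counterexamples of \cite{AAFH} over $\bQ$ have points over every
completion, so they leave the archimedean case open:
\begin{ques}\label{ques:main}
Let $X$ and $Y$ be smooth projective varieties, derived equivalent
over $\bR$. If $X$ has a real point, must $Y$ have one?
\end{ques}
We answer this in all dimensions, with no hypothesis on the varieties
or the equivalence.
\begin{theo}\label{theo:main}
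Let $X$ and $Y$ be smooth projective varieties, derived equivalent over
a real closed field $F$. Then $X(F)\neq\emptyset$ if and only if
$Y(F)\neq\emptyset$.
\end{theo}
To our knowledge, this is new even for Calabi-Yau threefolds and
hyperk\"ahler fourfolds. For such varieties we prove more. A nowhere
vanishing real form $\Omega_X$ of top degree orients all the components
of $X(\bR)$, and so defines a class
$[X(\bR)]\in H^{\dim X}(X(\bC),\bQ)$.
\begin{theo}\label{theo:class}
Let $X$ and $Y$ be smooth projective varieties over $\bR$ with trivial
canonical bundles. Let $\phi:H^*(X(\bC),\bQ)\ra H^*(Y(\bC),\bQ)$ be
induced by a derived equivalence over $\bR$. Then
$$\phi[X(\bR)]=\pm[Y(\bR)].$$
If $\Omega_X$ and $\Omega_Y$ are scaled so that
$|\int_{X(\bC)}\Omega_X\wedge\overline{\Omega}_X|=
|\int_{Y(\bC)}\Omega_Y\wedge\overline{\Omega}_Y|$, then
$$\int_{X(\bR)}|\Omega_X|=\int_{Y(\bR)}|\Omega_Y|.$$
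\end{theo}

For K3 surfaces, Hassett and Tschinkel recover Nikulin's invariants from
the action of conjugation on the Mukai lattice, and conclude that the
real loci are diffeomorphic. In general, the action of conjugation on
cohomology does not detect real points. Nor is the topology preserved:
we give derived equivalent threefolds whose real loci have six and eight
components.

Our argument uses Hermitian forms on morphism complexes. An equivalence
gives a family of objects $\cE_y$ on $X$, indexed by $y\in Y(\bC)$. When
the canonical bundle is trivial, Serre duality and conjugation equip
$\RHom(\cE_{\bar y},\cE_y)$ with a Hermitian form. The signatures of
these forms define a class in the topological K-theory of $Y(\bC)$. We
show that this class is the same as for the family of points $\cO_y$ on
$Y$. On the other hand, the fixed point formula expresses it as an
integral over $X(\bR)$. For a single object, indices of this kind appear
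in the physics of orientifolds, where they compute the charge of the
fixed locus; see Brunner and Hori \cite[\S 3.3]{BH}. Signatures in
families go back to Lusztig \cite{Lus}.

We begin with general properties of real derived equivalences and with
the example just mentioned. Theorem~\ref{theo:class} is proved in
Section~\ref{sect:trivial}. In Section~\ref{sect:general} we reduce
Theorem~\ref{theo:main} to it, by lifting the equivalence to the
$\bG_m$-torsors of the canonical bundles and fibering these by varieties
with trivial canonical bundle. The appendix contains the version of
Campana's quotient theorem needed for this step.

\section{Generalities on derived equivalence over the reals}

\subsection{Definitions}
Varieties are geometrically integral, and functors between derived
categories are derived. Let $X$ and $Y$ be smooth and projective over a
field $F$, with projections $p$ and $q$ from $X\times Y$. They are
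\emph{derived equivalent over $F$} if there is an $F$-linear exact
equivalence $D^b(X)\simeq D^b(Y)$.

We use the following standard facts \cite{Orl}, \cite[Ch.~4,~5]{Huy}.
Every such equivalence has the form $\Phi_{\cE}=q_*(\cE\otimes p^*(-))$
for a kernel $\cE\in D^b(X\times Y)$, unique up to isomorphism. The
varieties have the same dimension $n$. Both
$\cE^{\vee}\otimes p^*\omega_X[n]$ and $\cE^{\vee}\otimes q^*\omega_Y[n]$
are inverse to $\cE$ under convolution, whence
\begin{equation}\label{eq:serre}
\cE\otimes p^*\omega_X\simeq\cE\otimes q^*\omega_Y.
\end{equation}
Invertibility under convolution persists if we extend the ground field
or interchange the two factors.

\subsection{Cohomology}\label{subs:coh}
Let $F=\bR$, and write $H^*(X)$ for the singular cohomology of $X(\bC)$.
The equivalence induces an isomorphism
$$\phi:H^*(X,\bQ)\ra H^*(Y,\bQ),\qquad
\phi(v)=q_*\big(\ch(\cE)\sqrt{\td(X\times Y)}\;p^*v\big).$$
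The kernel $\cO_{\Delta}$ induces the identity. For each $k$, the map
$\phi$ preserves $\bigoplus_{a-b=k}H^{a,b}$. It is an isometry for the
Mukai pairing
$$\langle v,w\rangle=\int v^{\vee}\,w\,e^{c_1/2},\qquad
v^{\vee}=i^jv\ \text{ for }v\in H^j;$$
see \cite[Prop.~5.33, 5.39, 5.44]{Huy}.

Write $\sigma$ for the antiholomorphic involution of $X(\bC)$. Suppose
that $\omega_X$ is trivial, with a generator $\Omega_X$ defined over
$\bR$. Then $\sigma^*\Omega_X=\overline{\Omega}_X$, and $\Omega_X$
restricts to a volume form on $X(\bR)$. Let $[X(\bR)]$ be the Poincar\'e
dual of $X(\bR)$ with the resulting orientation. Another choice of
$\Omega_X$ changes it by at most a sign. Its intersection with
$[\Omega_X]$ is $\pm\int_{X(\bR)}|\Omega_X|$, so
\begin{equation}\label{eq:nonzero}
[X(\bR)]\neq0\iff X(\bR)\neq\emptyset.
\end{equation}

\subsection{Euler characteristics}
The next statement is not needed for the main theorems. It combines the
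compatibility of $\phi$ with conjugation, as used in \cite{HT}, with the
argument for the derived invariance of the signature \cite{Ant,Abu}.

\begin{prop}\label{prop:euler}
If $X$ and $Y$ are derived equivalent over $\bR$ then
$\chi(X(\bR))=\chi(Y(\bR))$.
\end{prop}
\begin{proof}
Both sides vanish when $n$ is odd, so let $n=2m$. Let $\iota$ act on
$H^{2k}$ by $(-1)^k\sigma^*$. This ring involution of $H^{\ev}$ preserves
integrals and fixes the Chern classes of bundles defined over $\bR$.
Hence it commutes with $\phi$. The symmetric part of the Mukai pairing on
$H^{\ev}(X,\bR)$ is $\int v^{\vee}w\cosh(c_1/2)$. Thus $\phi$ preserves
the nondegenerate symmetric form
$$(v,w)\mapsto\int v^{\vee}\,\iota(w)\cosh(c_1/2).$$
The classes of degree $>n$ form an isotropic subspace, whose orthogonal
consists of the classes of degree $\ge n$. The signature is therefore
that of $\int v\,\sigma^*w$ on $H^n$. By the signature theorem for
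involutions \cite[Prop.~6.15]{AS3}, this is the self-intersection number
of $X(\bR)$. Multiplication by $i$ identifies the tangent and normal
bundles of $X(\bR)$, so this number is $(-1)^m\chi(X(\bR))$.
\end{proof}

\section{An example with different real loci}

\begin{exam}
Consider the lattices
$$\Lambda_+=\bZ^2,\qquad\Lambda_-=\bZ(1,1)\oplus\bZ(1,-1)$$
in $\bR^2$. Complex conjugation makes $A=\bC^2/(\Lambda_++i\Lambda_-)$ a
real abelian surface, with a real involution $g(z_1,z_2)=(z_1,-z_2)$.
The standard Hermitian form is a polarization compatible with $g$ and
with conjugation. It identifies the dual surface with
$\hat A=\bC^2/(\Lambda_-^*+i\Lambda_+^*)$, where $g$ and conjugation act
by the same formulas. We have
$$\pi_0(A(\bR))=\tfrac12\Lambda_-/\Lambda_-,\qquad
\pi_0(\hat A(\bR))=\tfrac12\Lambda_+^*/\Lambda_+^*.$$
The involution $g$ has three orbits on the first set and four on the
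second.

Let $C=\bC/\bZ[i]$, and let $\gamma$ act on $A\times C$ and
$\hat A\times C$ by $(a,z)\mapsto(ga,z+\frac12)$. The action is free, and
$$X=(A\times C)/\gamma,\qquad Y=(\hat A\times C)/\gamma$$
are dual abelian schemes over $C/\gamma$. The relative Poincar\'e bundle
gives a derived equivalence over $\bR$ \cite[Th.~1.1]{Muk}.

The equation $\bar z+\frac12=z$ has no solution in $C$. Hence
$X(\bR)=(A(\bR)\times C(\bR))/\gamma$, and likewise for $Y$. The two
components of $C(\bR)$ are each stable under $\gamma$. Thus $X(\bR)$ has
six connected components and $Y(\bR)$ has eight.
\end{exam}

\section{Varieties with trivial canonical bundle}\label{sect:trivial}

Until the last step of the proof of Theorem~\ref{theo:class}, the
integer $n$ is a positive multiple of four. Sesquilinear forms are
linear in the first variable.

\subsection{Hermitian families}
\begin{defi}
A \emph{Hermitian family} $W$ over a compact manifold $M$ consists of:
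\begin{itemize}
\item a closed manifold $N$, possibly disconnected, with an involution
$\sigma$ and an invariant positive smooth measure;
\item a $\bZ$-graded Hermitian vector bundle $\cW$ on $M\times N$, with a
unitary involution $J$ covering $1\times\sigma$ and sending degree $k$ to
degree $n-k$;
\item a smooth family of first order differential operators $d$ of
degree one on the spaces $W_s=C^{\infty}(N,\cW_s)$, $s\in M$, such that
$d^2=0$, $d^*=JdJ$, and $D=d+d^*$ is elliptic.
\end{itemize}
\end{defi}
Put $h(a,b)=(Ja,b)_{L^2}$. This is a Hermitian form, and $d^*=JdJ$ is
equivalent to
\begin{equation}\label{eq:selfadj}
h(da,b)=h(a,db).
\end{equation}
The involution $J$ commutes with $D$. Hence it preserves
$\ker D=H^*(W_s)$, and $h$ is nondegenerate on cohomology. It also
preserves the parity of the degree. Let $D^{\pm}$ be the restriction of
$D:W^{\ev}\ra W^{\odd}$ to the $(\pm1)$-eigenspace of $J$. The
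\emph{signature} of the family is
$$\sig(W)=\ind(D^+)-\ind(D^-)\in K^0(M).$$
It is additive for direct sums, which are formed by taking disjoint
unions of the manifolds $N$. It changes sign when $J$ is replaced
by $-J$.

The following lemma is a form of the homotopy invariance of signatures
\cite{Lus,HS}. We prove it by Ranicki's algebraic surgery \cite{Ran}.

\begin{lemm}\label{lemm:cancel}
Let $W$ be a Hermitian family, $V$ a bounded complex of smooth vector
bundles on $M$, and $f:V\ra W$ a smooth family of chain maps. Assume:
\begin{enumerate}
\item for every $s$, the map $H^*(V_s)\ra H^*(W_s)$ is injective and its
image has half the dimension of the target;
\item there is a smooth sesquilinear form $\theta$, pairing $V^k$ with
$V^{n+1-k}$, such that $h(fv,fw)=\theta(dv,w)+\theta(v,dw)$.
\end{enumerate}
Then $\sig(W)=0$.
\end{lemm}
\begin{proof}
Replacing $\theta$ by its Hermitian part, we may assume it is Hermitian.
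Let $V^{\dagger}$ be the complex whose degree $k$ term is the bundle of
antilinear functionals on $V^{n-k}$, with $(d\xi)(w)=\xi(dw)$. Define
$f^{\dagger}:W\ra V^{\dagger}$ and $\theta:V\ra V^{\dagger}$ by
$$(f^{\dagger}a)(w)=h(a,fw),\qquad(\theta v)(w)=\theta(v,w).$$
Then $f^{\dagger}$ is a chain map, $\theta$ has degree $-1$, and
$f^{\dagger}f=\theta d+d\theta$. It follows that
$$d'(v,a,\xi)=(-dv,\ fv+da,\ \theta v+f^{\dagger}a-d\xi)$$
is a differential on $W'=V[1]\oplus W\oplus V^{\dagger}[-1]$.

For each $s$, consider
$$0\ra H^*(V_s)\stackrel{f}{\ra}H^*(W_s)
\stackrel{f^{\dagger}}{\ra}H^*(V_s^{\dagger})\ra0.$$
The composition is zero. The map $f^{\dagger}$ is surjective, because
$f$ is injective and $h$ is nondegenerate on cohomology. By (1) the
sequence is exact. The three-step filtration of $W'_s$ now shows that
$W'_s$ is acyclic.

For $x=(v,a,\xi)$ and $y=(w,b,\eta)$, put
$$h'(x,y)=h(a,b)+\xi(w)+\overline{\eta(v)}.$$
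This Hermitian form pairs degrees $k$ and $n-k$. We compute
$$h'(d'x,y)=h(da,b)+\theta(v,w)+h(fv,b)+h(a,fw)
-\xi(dw)-\overline{\eta(dv)}.$$
The right side is Hermitian in $x$ and $y$, so $h'(d'x,y)=h'(x,d'y)$.
Choose a metric on $V$ making the grading orthogonal. Then $h'$ is
represented by a unitary involution $J'$, which equals $J$ on $W$ and
interchanges $V[1]$ and $V^{\dagger}[-1]$. Thus $d'^*=J'd'J'$, and
$D'=d'+d'^*$ commutes with $J'$.

The operator $D'$ differs from $0\oplus D\oplus0$ by a family of finite
rank smoothing operators. So it is self-adjoint and Fredholm, and its
kernel consists of smooth elements killed by $d'$ and $d'^*$. By
acyclicity, $D'$ is invertible. The linear homotopy from $D'$ to
$0\oplus D\oplus0$ consists of odd Fredholm operators commuting with
$J'$. Hence, for each sign,
$$\ind(D^{\pm})+[U^{\ev,\pm}]-[U^{\odd,\pm}]=0,\qquad
U=V[1]\oplus V^{\dagger}[-1].$$
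Since $J'$ interchanges the summands of $U$, we have
$U^{\ev,+}\simeq U^{\ev,-}$ and $U^{\odd,+}\simeq U^{\odd,-}$. Therefore
$\ind(D^+)=\ind(D^-)$.
\end{proof}

\subsection{The family attached to a kernel}
Let $S$ and $X$ be smooth projective varieties over $\bR$, where $X$ has
dimension $n$ and a nowhere vanishing real $n$-form $\Omega$. Let $\cE$
be a bounded complex of vector bundles on $S\times X$, defined over
$\bR$. For $s',s\in S(\bC)$, consider the total Dolbeault complex
$$\cA(s',s)=A^{0,*}\big(X(\bC),\cH om^{\bullet}(\cE_{s'},\cE_s)\big).$$
These are the morphism complexes of a differential graded category. On
$\cA(s,s)$ there is a trace
$$\Tr(a)=\int_{X(\bC)}\Omega\wedge\str(a),$$
where $\str$ is the supertrace. It vanishes outside degree $n$ and
satisfies
$$\Tr(da)=0,\qquad\Tr(ab)=(-1)^{|a||b|}\Tr(ba).$$
On cohomology, $\Tr(ab)$ is the Serre duality pairing.

The real structures give an antilinear involution
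$c:\cA(s',s)\ra\cA(\bar s',\bar s)$, acting on forms by
$\alpha\mapsto\overline{\sigma^*\alpha}$. It commutes with $d$ and with
composition. As $n$ is even, $\sigma$ preserves the orientation of
$X(\bC)$, so $\Tr(ca)=\overline{\Tr(a)}$.

Put $W_s=\cA(\bar s,s)$, and define
\begin{equation}\label{eq:form}
h(a,b)=u_{|a|}\Tr\big(c(b)\,a\big),\qquad u_k=(-1)^{k(k-1)/2}.
\end{equation}
Since $4\mid n$, we have
\begin{equation}\label{eq:signs}
u_{n-k}=u_{k+1}=(-1)^ku_k.
\end{equation}
For $|a|=k$ and $|b|=n-k$, we get
$$\overline{h(a,b)}=u_k\Tr(b\,c(a))=(-1)^ku_k\Tr(c(a)\,b)=h(b,a).$$
For $|a|=k$ and $|b|=n-k-1$, the identity $\Tr\,d(c(b)a)=0$ gives
$$h(a,db)=(-1)^ku_k\Tr(c(b)\,da)=h(da,b).$$
Thus $h$ is Hermitian and satisfies (\ref{eq:selfadj}).

Choose conjugation-invariant Hermitian metrics on $X(\bC)$ and on the
terms of $\cE$. Give $X(\bC)$ the measure $|\Omega\wedge e|$, where $e$ is
a local $(0,n)$-form of length one. The wedge product
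$\Lambda^{0,j}\times\Lambda^{0,n-j}\ra\Lambda^{0,n}$ and the trace
pairing are unitary dualities, and $c$ is antiunitary. Hence
$h(a,b)=(Ja,b)_{L^2}$ for a unitary bundle map $J$ covering $\sigma$.
Since $h$ is Hermitian, $J$ is self-adjoint, so $J^2=1$. The operator $D$
has the same principal symbol as $\bar\partial+\bar\partial^*$. We have
constructed a Hermitian family $W(\cE)$ over $M=S(\bC)$.

\subsection{The fixed point formula}
We recall the formula of Atiyah, Segal, and Singer \cite{AS2,AS3}, for an
involution and in families \cite{AS4}, \cite[Th.~1.1]{LM}. Let $D$ be a
family over $M$ of elliptic operators on $N$, commuting with an
involution $J$ that covers $\sigma$. Let $L\subset N$ be the fixed locus
and $\nu$ its normal bundle. The restriction of the symbol to
$M\times T^*L$ splits under $J$ into classes $\zeta^+$ and $\zeta^-$.
Then
\begin{equation}\label{eq:fixed}
\ind(D^+)-\ind(D^-)=
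\ind_L\left(\frac{\zeta^+-\zeta^-}{[\Lambda^*\nu\otimes\bC]}\right)
\quad\text{in }K^0(M)\otimes\bQ.
\end{equation}
Here $\Lambda^*\nu$ is the sum of all exterior powers, without signs, and
the right side is zero if $L$ is empty.

Let $\psi$ be the ring automorphism of even rational cohomology that
multiplies $H^{2k}$ by $2^k$.

\begin{prop}\label{prop:index}
There is a sign $\epsilon_n$, depending only on $n$, such that
$$\ch\sig W(\cE)=\epsilon_n\,
\psi\left(\int_{X(\bR)}\ch(\cE)\sqrt{\td(X)}\right)
\quad\text{in }H^{\ev}(S,\bQ).$$
The integral is taken along the fibers of $S(\bC)\times X(\bR)\ra S(\bC)$,
oriented by $\Omega$.
\end{prop}
\begin{proof}
The symbol of $D$ does not involve the differential of $\cE$, so we may
set that differential to zero. Then $W(\cE)$ is a sum of complexes with
coefficients in $\cH om(\cE^i_{\bar s},\cE^j_s)$. The involution $J$
interchanges the summands $(i,j)$ and $(j,i)$, so those with $i\neq j$
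contribute zero. On the summand $(i,i)$, the form is $(-1)^i$ times the
form for the bundle $\cE^i$ placed in degree zero. We may thus assume
that $\cE$ is a vector bundle.

Let $L=X(\bR)$. At $x\in L$, choose real coordinates $z_1,\ldots,z_n$
such that the $e_j=d\bar z_j$ are orthonormal at $x$ and $\Omega_x$ is a
positive multiple of $dz_1\wedge\cdots\wedge dz_n$. Restriction of forms
identifies $\Lambda^{0,*}_x$ with $\Lambda^*T^*_xL\otimes\bC$, which we
regard as the Clifford algebra. Up to a constant factor, the symbol of
$D$ at $\xi\in T^*_xL$ is left Clifford multiplication by $\xi$.

Choose an orthonormal basis of $\cE_{s,x}$ and the conjugate basis of
$\cE_{\bar s,x}$. This identifies $\Hom(\cE_{\bar s,x},\cE_{s,x})$ with
square matrices, that is, with $\cE_{s,x}\otimes\cE_{s,x}$. The pairing
$\operatorname{tr}(\overline BA)$ is the inner product of $A^t$ and $B$.
By (\ref{eq:form}), we conclude that along $L$
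$$J=J_0\otimes(\text{transposition}),$$
where $J_0$ is the involution for the trivial line bundle.

The same formula shows that $J_0(1)=\pm e_1\cdots e_n$, with a sign
depending only on $n$. Since $J$ commutes with $D$ and $\sigma$ fixes
$T^*L$, the map $J_0$ commutes with left Clifford multiplication. So it
is right multiplication by $\pm e_1\cdots e_n$. Its product with the
parity operator is left multiplication by $\pm e_1\cdots e_n$. Up to a
sign depending only on $n$, this is the grading that defines the
signature operator of $L$ for the orientation given by $\Omega$.
Therefore
$$\zeta^+-\zeta^-=\epsilon_n\,\zeta_{\mathrm{sign}}\cdot
\big([\Sym^2\cE]-[\Lambda^2\cE]\big),$$
where $\zeta_{\mathrm{sign}}$ is the symbol of the signature operator. In
particular, the sign is the same on every component of $L$.

Let $\pm x_1,\ldots,\pm x_{n/2}$ be the Chern roots of $TL\otimes\bC$.
Since $\nu\simeq TL$, we have
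$$\ch(\Lambda^*\nu\otimes\bC)=\prod_j4\cosh^2(x_j/2).$$
Moreover, $\ch(\Sym^2\cE)-\ch(\Lambda^2\cE)=\psi\ch(\cE)$. The index
density of the twisted signature operator is $\prod_jx_j/\tanh(x_j/2)$
times the Chern character of the coefficients \cite{AS3,AS4}. Thus
(\ref{eq:fixed}) gives
$$\ch\sig W(\cE)=\epsilon_n\,2^{-n/2}\int_L\psi\ch(\cE)
\prod_j\frac{x_j}{\sinh x_j}.$$
Now $TX|_L=TL\otimes\bC$, so
$$\sqrt{\td(X)}\big|_L=\prod_j\frac{x_j/2}{\sinh(x_j/2)}.$$
Applying $\psi$ to this class gives the product in the integral. Finally,
integration over $L$ lowers degrees by $n$, so
$2^{-n/2}\int_L\psi(\cdot)=\psi\int_L(\cdot)$.
\end{proof}

\begin{exam}
Let $S$ be a point, $X$ a real hyperk\"ahler fourfold, and $\cE=\cO_X$.
The form on $H^0(\cO_X)\oplus H^4(\cO_X)$ is hyperbolic and $H^2(\cO_X)$
is a line, so $\sig W(\cE)=\pm1$. Proposition~\ref{prop:index} says that
the four-manifold $X(\bR)$ has signature $\pm8$. For the Hilbert square of
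a K3 surface without real points this can be checked directly. There
$X(\bR)$ is the quotient of the surface by a free involution, and the
surface has signature $-16$.
\end{exam}

\subsection{Proof of Theorem~\ref{theo:class}}
Assume first that the common dimension $n$ of $X$ and $Y$ is a positive
multiple of four. Represent the kernel by a bounded complex $\cE$ of
vector bundles over $\bR$, and view it on $Y\times X$. Let $\cF$ be a
bounded resolution of $\cO_{\Delta}$ on $Y\times Y$ by vector bundles
over $\bR$. Both give Hermitian families over $Y(\bC)$. The first is
formed on $X$ using $\Omega_X$, and the second on $Y$ using $\Omega_Y$.

\begin{prop}\label{prop:compare}
After multiplying $\Omega_Y$ by a suitable nonzero real number, we have
$\sig W(\cE)=\sig W(\cF)$.
\end{prop}
\begin{proof}
Let $T=Y\times Y$, with the involution $\tau$ interchanging the factors.
On $T\times X$ consider
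$$\cH=\cH om^{\bullet}(p_{13}^*\cE,p_{23}^*\cE).$$
Since $\cE^{\vee}[n]$ is inverse to $\cE$ under convolution, we have
$p_{12*}\cH\simeq\cO_{\Delta}[-n]$ over $\bR$. Fix a bounded complex $V$ of
vector bundles on $T$, defined over $\bR$ and representing
$\cO_{\Delta}[-n]$.

By adjunction, the isomorphism $V\ra p_{12*}\cH$ is represented by a
closed element
$$f_{\cE}\in A^{0,*}\big((T\times X)(\bC),
\cH om^{\bullet}(p_{12}^*V,\cH)\big)$$
of total degree zero. By averaging we may take it invariant under $c$.
Restriction to the fibers over $t=(y',y)\in T(\bC)$ gives a smooth family
of chain maps
$$f_{\cE,t}:V_t\ra\cA(y',y),\qquad c\circ f_{\cE,t}=f_{\cE,\bar t}\circ c.$$
They are quasi-isomorphisms, by base change.

Compose $\tau^*f_{\cE}$ with $f_{\cE}$ and integrate along $X(\bC)$:
$$\beta_{\cE}=\int_{X(\bC)}\Omega_X\wedge\str(\tau^*f_{\cE}\cdot f_{\cE})
\in A^{0,*}\big(T(\bC),(\tau^*V\otimes V)^{\vee}\big).$$
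This element is closed, invariant under $c$, and of total degree $-n$.
Its component of form degree zero is the family of pairings
$$\beta^0_{\cE}(w,v)=\Tr\big(f_{\cE}(w)f_{\cE}(v)\big),\qquad
w\in V_{\tau t},\ v\in V_t.$$
For $t\in\Delta$ this induces Serre duality on a nonzero cohomology
space. Hence the cohomology class of $\beta_{\cE}$ is nonzero.

Since $\omega_Y$ is trivial, $\cO_{\Delta}^{\vee}\simeq\cO_{\Delta}[-n]$.
So this class lies in
$$\Hom_{T_{\bC}}(\tau^*V\otimes V,\cO[-n])\simeq
\Hom_{T_{\bC}}(\cO_{\Delta},\cO_{\Delta})=\bC.$$
The same construction applies to $\cF$, with the same complex $V$, and
gives $f_{\cF}$ and $\beta_{\cF}$. The classes of $\beta_{\cE}$ and
$\beta_{\cF}$ are nonzero real elements of one line. After rescaling
$\Omega_Y$ by a real number, $\beta_{\cE}-\beta_{\cF}$ is therefore exact.
Taking components of form degree zero, we obtain a smooth family of
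bilinear pairings $\kappa$ with
\begin{equation}\label{eq:homotopy}
(\beta^0_{\cE}-\beta^0_{\cF})(w,v)=\kappa(dw,v)+(-1)^{|w|}\kappa(w,dv).
\end{equation}

Now restrict to the points $t=(\bar y,y)$, where $\tau t=\bar t$. Let $W$
be the sum of $W(\cE)$ and $W(\cF)$, with the form negated on the second
summand, and let $f=(f_{\cE},f_{\cF}):V\ra W$. Both components of $f$ are
fiberwise quasi-isomorphisms. This gives condition (1) of
Lemma~\ref{lemm:cancel}. By (\ref{eq:form}),
$$h(fv,fw)=u_{|v|}(\beta^0_{\cE}-\beta^0_{\cF})(cw,v).$$
By (\ref{eq:signs}) and (\ref{eq:homotopy}), condition (2) holds with
$\theta(v,w)=u_{|v|}\kappa(cw,v)$. The lemma gives
$\sig W(\cE)-\sig W(\cF)=\sig(W)=0$.
\end{proof}

Rescaling $\Omega_Y$ changes $[Y(\bR)]$ by at most a sign. As $\psi$ is
invertible, Propositions~\ref{prop:index} and \ref{prop:compare} give
$$\int_{X(\bR)}\ch(\cE)\sqrt{\td(X)}=
\pm\int_{Y(\bR)}\ch(\cO_{\Delta})\sqrt{\td(Y)}
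\quad\text{in }H^*(Y,\bQ).$$
Multiply by $\sqrt{\td(Y)}$. The left side becomes $\phi[X(\bR)]$. The
right side becomes, up to sign, the image of $[Y(\bR)]$ under the
transform with kernel $\cO_{\Delta}$. Thus $\phi[X(\bR)]=\pm[Y(\bR)]$.

For arbitrary $n$, choose a real abelian variety $A$ such that $n+\dim A$
is a positive multiple of four. The kernel $\cE\boxtimes\cO_{\Delta}$
gives an equivalence between $X\times A$ and $Y\times A$, acting on
cohomology by $\phi\otimes1$. We find
$$\phi[X(\bR)]\otimes[A(\bR)]=\pm[Y(\bR)]\otimes[A(\bR)].$$
By (\ref{eq:nonzero}), $[A(\bR)]\neq0$, and the first assertion follows.

For the second, $\phi$ takes $H^{n,0}(X)$ to $H^{n,0}(Y)$, so
$\phi[\Omega_X]=a[\Omega_Y]$ for some $a\in\bC$. As $\phi$ is rational,
$\phi[\overline{\Omega}_X]=\bar a[\overline{\Omega}_Y]$. On $H^n$ the Mukai
pairing is $i^n$ times the intersection pairing. Our normalization thus
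forces $|a|=1$, and
$$\int_{X(\bR)}|\Omega_X|=\big|\langle[X(\bR)],[\Omega_X]\rangle\big|
=\big|\langle[Y(\bR)],[\Omega_Y]\rangle\big|=\int_{Y(\bR)}|\Omega_Y|.$$
This completes the proof of Theorem~\ref{theo:class}. \qed

\section{The general case}\label{sect:general}

We deduce Theorem~\ref{theo:main} from the following statement.
\begin{prop}\label{prop:reduce}
Let $X$ and $Y$ be smooth projective varieties, derived equivalent over
$\bR$, with $X(\bR)\neq\emptyset$. There exist smooth projective varieties
$X'$ and $Y'$ over $\bR$ such that
\begin{itemize}
\item $X'$ and $Y'$ have trivial canonical bundles and are derived
equivalent over $\bR$;
\item $X'(\bR)\neq\emptyset$;
\item there is a morphism $Y'\ra Y$ over $\bR$.
\end{itemize}
\end{prop}
The first step of the proof is modeled on the lifting of equivalences to
canonical covers by Bridgeland and Maciocia \cite{BM}. The last step,
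restricting an equivalence to fibers, is close to arguments of Toda
\cite{Tod} and of Lieblich and Olsson \cite{LO}.

In this section $\cD(U)$ is the stable $\infty$-category of
quasi-coherent complexes on $U$. We use two results from
\cite[Th.~8.9]{Toe} and \cite[Th.~1.2]{BFN}. Let $U$ and $U'$ be
quasi-projective schemes, flat over a ring $R$.
\begin{itemize}
\item Integral transforms identify $\cD(U\times_RU')$ with the category
of $R$-linear colimit-preserving functors $\cD(U)\ra\cD(U')$.
\item For a commutative $R$-algebra $R'$, the category of $R'$-modules in
$\cD(U)$ is $\cD(U)\otimes_RR'=\cD(U\times_R\Spec R')$.
\end{itemize}

\subsection{Lifting to the canonical torsors}
Let $\pi_X:P\ra X$ and $\pi_Y:Q\ra Y$ be the complements of the zero
sections in the canonical bundles. The bundles $\pi_X^*\omega_X$ and
$\omega_{P/X}$ are trivial, hence so is $\omega_P$. Likewise $\omega_Q$ is
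trivial.

\begin{lemm}\label{lemm:lift}
There is an $\bR$-linear equivalence $\Psi:\cD(P)\ra\cD(Q)$ whose kernel
$\cG$ has bounded coherent cohomology. The support $Z\subset P\times Q$
of $\cG$ is proper over $P$ and over $Q$, and its fibers over complex
points of either factor are nonempty and connected.
\end{lemm}
\begin{proof}
The total space of $\omega_X$ is the relative spectrum of the tensor
algebra of $\omega_X^{-1}$. A quasi-coherent complex on it is thus an
object $K\in\cD(X)$ with a map $K\ra K\otimes\omega_X$. The full
subcategory where this map is invertible is $\cD(P)$. By
(\ref{eq:serre}), the equivalence $\Phi=\Phi_{\cE}:\cD(X)\ra\cD(Y)$
intertwines $-\otimes\omega_X$ with $-\otimes\omega_Y$. It therefore
induces an equivalence $\Psi$ with $\pi_{Y*}\Psi\simeq\Phi\pi_{X*}$. By
adjunction, $\Psi\pi_X^*\simeq\pi_Y^*\Phi$. In terms of kernels,
$$(1\times\pi_Y)_*\cG\simeq(\pi_X\times1)^*\cE,\qquad
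(\pi_X\times1)_*\cG\simeq(1\times\pi_Y)^*\cE.$$
The maps $\pi_X$ and $\pi_Y$ are affine. Hence $\cG$ has bounded coherent
cohomology, and $Z$ is finite over $P\times Y$ and over $X\times Q$. This
proves properness.

The kernel $\cG$ is invertible under convolution, and remains so over
$\bC$. For $x\in P(\bC)$, the fiber of $Z$ over $x$ is the support of
$\Psi(\cO_x)$. This object has endomorphism ring $\bC$, so its support is
nonempty and connected. The transposed kernel is also invertible, which
gives the statement for $Q$.
\end{proof}

\subsection{A common base}
For $I\subset P(\bC)$, let $Z(I)\subset Q(\bC)$ be its image under the
correspondence $Z$. Define $Z^t$ likewise in the other direction. Both
operations preserve Zariski closed subsets. The relation
$$\Gamma=\{(x,x'):Z(x)\cap Z(x')\neq\emptyset\}\subset P\times P$$
is reflexive and symmetric. It is the image of $Z\times_QZ$, so it is
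closed and proper over $P$. Its fiber over $x$ is the union of the
connected sets $Z^t(y)$, $y\in Z(x)$, all of which contain $x$. So its
fibers are connected. There is a similar relation on $Q$. We refer to the
classes of the equivalence relations they generate simply as
\emph{classes}. The operations $Z$ and $Z^t$ are inverse bijections
between classes in $P$ and classes in $Q$.

Theorem~\ref{theo:quotient} of the appendix gives dense open subsets and
smooth projective morphisms
$$P\supset P^0\ra B_1,\qquad Q\supset Q^0\ra B_2$$
over $\bR$, with smooth bases, whose complex fibers are irreducible and
are exactly the classes meeting $P^0$ and $Q^0$.

The set $Z^t(Q\setminus Q^0)$ is a closed union of classes. It is not all
of $P$, as it misses $Z^t(Q^0)$. Remove it from $P^0$, and symmetrically
for $Q^0$. This amounts to shrinking $B_1$ and $B_2$. Afterwards
\begin{equation}\label{eq:saturated}
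Z\cap(P^0\times Q)=Z\cap(P\times Q^0).
\end{equation}
The image of this set in $B_1\times B_2$ is closed, and is proper and
bijective over each factor. The factors are normal and the characteristic
is zero, so this image is the graph of an isomorphism. We may therefore
shrink $B_1$ and $B_2$ together so that both are affine and
(\ref{eq:saturated}) still holds. Write $B_i=\Spec R_i$. Then
$H^0(P^0,\cO)=R_1$ and $H^0(Q^0,\cO)=R_2$.

\subsection{Proof of Proposition~\ref{prop:reduce}}
The category $\cD(P)$ has a semiorthogonal decomposition into the
complexes supported off $P^0$ and the direct images of complexes on
$P^0$. The same holds for $Q$. By (\ref{eq:saturated}), $\Psi$ takes each
of the two components into the corresponding one. As $\Psi$ is an
equivalence, it is an equivalence on each component. Thus
$\cG^0=\cG|_{P^0\times Q^0}$ defines an equivalence
$\Psi^0:\cD(P^0)\ra\cD(Q^0)$.

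The category $\cD(P^0\times Q^0)$ is linear over $R=R_1\otimes_{\bR}R_2$,
so $\RHom(\cG^0,\cG^0)$ is an associative algebra over $R$. Convolution
with the inverse kernel identifies it with
$\RHom_{P^0\times P^0}(\cO_{\Delta},\cO_{\Delta})$, compatibly with the
action of $R_1$. It therefore has no cohomology in negative degrees, and
its degree zero cohomology $R'$ is isomorphic to $R_1$ through the
structure map. By symmetry, $R_2\ra R'$ is an isomorphism too. Use these
maps to identify $B_1$ and $B_2$ with $B=\Spec R'$.

Truncation gives a morphism of algebras over $R$
$$R'\simeq\tau^{\le0}\RHom(\cG^0,\cG^0)\ra\RHom(\cG^0,\cG^0).$$
So $\cG^0$ is an $R'$-module in $\cD(P^0\times Q^0)$. Since
$P^0\times Q^0$ is flat over $R$, this means that $\cG^0$ is the direct
image of a complex on $P^0\times_BQ^0$. Hence $\Psi^0$ is an $R'$-linear
equivalence. For $b\in B(\bR)$, base change along $R'\ra\bR$ gives an
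$\bR$-linear equivalence $\cD(P_b)\simeq\cD(Q_b)$ between the fibers.
Passing to compact objects, we get $D^b(P_b)\simeq D^b(Q_b)$.

The fibers $P_b$ and $Q_b$ are smooth projective varieties with trivial
normal bundles in $P$ and $Q$. By adjunction, their canonical bundles are
trivial. Since $X(\bR)\neq\emptyset$, the smooth variety $P$ has a real
point, and so its real points are Zariski dense. Choose one in $P^0$ and
let $b$ be its image. Then $X'=P_b$ and $Y'=Q_b$ have the required
properties, the morphism $Y'\ra Y$ being the restriction of $\pi_Y$. \qed

\subsection{Proof of Theorem~\ref{theo:main}}
Let $F=\bR$ and suppose that $X(\bR)\neq\emptyset$. Take $X'$ and $Y'$ as
in Proposition~\ref{prop:reduce}. By (\ref{eq:nonzero}) we have
$[X'(\bR)]\neq0$, so Theorem~\ref{theo:class} gives $[Y'(\bR)]\neq0$. Thus
$Y'$ has a real point, and so does $Y$. The converse follows by symmetry.

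Now let $F$ be any real closed field. Spread out $X$ and $Y$, the kernel,
and its inverse over a finitely generated $\bQ$-subalgebra $A\subset F$.
We obtain smooth projective families over $\Spec A$ whose fibers $X_t$ and
$Y_t$ are derived equivalent varieties. The assertion that every rational
point $t$ of $\Spec A$ satisfies
$$X_t\text{ has a rational point}\iff Y_t\text{ has a rational point}$$
is a first-order sentence with coefficients in $\bQ$. We have proved it
over $\bR$. By the Tarski-Seidenberg principle \cite[Ch.~5]{BCR}, it holds
over $F$. Apply it to the point given by the inclusion $A\subset F$. \qed

\begin{coro}
Let $X$ and $Y$ be smooth projective varieties, derived equivalent over a
field $F$.
\begin{enumerate}
\item The element $-1$ is a sum of squares in $F(X)$ if and only if it is
a sum of squares in $F(Y)$.
\item If $F$ is a number field, then $X$ and $Y$ have points at the same
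archimedean places.
\item If $F=\bQ$, then $X$ has a point over some totally real number
field if and only if $Y$ does.
\end{enumerate}
\end{coro}
\begin{proof}
Theorem~\ref{theo:main} applies over every real closed extension of $F$,
which gives (2). The function field of a smooth variety is formally real
if and only if the variety has a point over such an extension, which
gives (1). For (3), a smooth variety over $\bQ$ has a point over a totally
real number field if and only if it has a real point, by a theorem of
Moret-Bailly \cite[Th.~1.3]{MB}.
\end{proof}

The index argument is specific to $\bR$. It does not address Esnault's
question over $p$-adic or finite fields.

\section*{Appendix: Quotients by proper relations}
The following is a variant of Campana's quotient theorem \cite{Cam},
\cite[\S IV.4]{Kol}. We apply it to varieties that are not proper, so we
include a proof.

\begin{theo}\label{theo:quotient}
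Let $P$ be a smooth quasi-projective variety over $\bR$. Let
$\Gamma\subset P\times P$ be a closed, reflexive, symmetric relation,
proper over $P$, whose complex fibers are connected. There exist a dense
open subset $P^0\subset P$, a smooth variety $B$, and a smooth projective
surjection $P^0\ra B$, all over $\bR$, such that each complex fiber is
irreducible and is a class of the equivalence relation on $P(\bC)$
generated by $\Gamma$.
\end{theo}
\begin{proof}
We work first over $\bC$. Let $\Gamma_k$ be the $k$-fold composite of
$\Gamma$. It is closed and proper over $P$, and its fibers $\Gamma_k(x)$
are connected. The class of $x$ is $\bigcup_k\Gamma_k(x)$. As $\bC$ is
uncountable, an irreducible closed subset of this class lies in a single
$\Gamma_k(x)$. In particular, it is projective.

Fix a countable algebraically closed field $k_0\subset\bC$ over which $P$
and $\Gamma$ are defined. Call a point \emph{very general} if it lies in
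no proper closed subset defined over $k_0$. Among the irreducible closed
subsets that contain a very general point and lie in one class, choose
$N$ of maximal dimension. Then $N\times N\subset\Gamma_k$ for some $k$.

Let $t_0$ be the point of the Hilbert scheme of $P$ defined by $N$, and
let $T$ be its closure over $k_0$, with the reduced structure. A
constructible subset of $T$ that is defined over $k_0$ and contains $t_0$
contains a neighborhood of $t_0$. Shrinking $T$ over $k_0$, we may assume
that every fiber $N_t$ of the universal family $\cU\ra T$ is integral, of
dimension $\dim N$, and satisfies $N_t\times N_t\subset\Gamma_k$. Then
$\cU$ is integral. The map $e:\cU\ra P$ is dominant, since it is defined
over $k_0$ and its image contains a very general point.

We claim that if an irreducible closed subset $G$ lies in one class and
meets $N$, then $G\subset N$. Choose $z\in G\cap N$ and $l$ with
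$G\subset\Gamma_l(z)$. Let $G'$ be a component of $e^{-1}(G)$ through
$(t_0,z)$. Since $P$ is smooth,
$$\dim G'\ge\dim G+\dim\cU-\dim P\ge\dim G.$$
Let $T'$ be the closure of the image of $G'$ in $T$. For a dense set of
$t\in T'$, the fiber $N_t$ meets $G$ and so lies in $\Gamma_{k+l}(z)$. By
flatness, $\cU|_{T'}$ is irreducible and these fibers are dense in it.
Hence the closure of $e(\cU|_{T'})$ is irreducible, contains $N$, and lies
in one class. By maximality it equals $N$. Thus $N_t=N$ for all
$t\in T'$, which means that $T'=\{t_0\}$. It follows that $G'$ embeds in
$G\cap N$. The dimension estimate now gives $G\subset N$, as claimed.

Let $x\in N$. By the claim, each component of $\Gamma_j(x)$ is contained
in $N$ or disjoint from it. As $\Gamma_j(x)$ is connected, it is contained
in $N$. So $N$ is a class.

The condition $\Gamma(N_t)=N_t$ is constructible, is defined over $k_0$,
and holds at $t_0$. Shrinking $T$ again, we may assume that every $N_t$ is
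a class. Distinct classes are disjoint, so $e$ is injective and dominant.
By Zariski's main theorem, it is an open immersion.

Conjugation permutes the classes. Hence $P^0=e(\cU)\cap\sigma(e(\cU))$ is a
dense open union of classes. Their Hilbert points form an open subset
$B\subset T$, which is stable under conjugation. Therefore $B$, $P^0$, and
the projective morphism $P^0\ra B$ descend to $\bR$. By generic
smoothness, we may shrink $B$ so that both $B$ and $P^0\ra B$ are smooth.
\end{proof}

\end{document}
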